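# Finite-time blow-up for the unforced SQG equation in well-posedness classes above $H^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct compactly supported classical solutions of the inviscid surface quasi-geostrophic equation on $\mathbb R^2$, without forcing, whose gradient becomes infinite in finite time. The data have two derivatives in $L^2$ plus any prescribed number of logarithmic derivatives, a class in which the equation is locally well-posed. They are smooth away from one point. The singularity is produced by a cascade of shear instabilities of thin filaments.

## 1. Introduction

The surface quasi-geostrophic equation is
$$\partial_t\theta+u[\theta]\cdot\nabla\theta=0,\qquad u[\theta]=\nabla^\perp(-\Delta)^{-1/2}\theta,\qquad \nabla^\perp=(-\partial_y,\partial_x),\tag{SQG}$$
for $z=(x,y)\in\mathbb R^2$.

Bianchini, Córdoba and Martínez-Zoroa [1] proved that the incompressible porous media (IPM) equation is strongly ill-posed in $H^2$, even near a stable stratification. SQG is also strongly ill-posed in $H^2$ [2, 3]. In these results regularity is lost instantly, in a space with no local theory. The question behind them is whether these active scalars form singularities from data for which there *is* a local theory.

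For IPM the answer is yes. After the forced constructions [4, 5], Zheng [6] and Dai [7] obtained unforced blow-up from smooth periodic data. For SQG the question goes back to Constantin, Majda and Tabak [8]. The best previous results are the following.

- Smooth SQG solutions can exhibit large norm growth [9]. There are solutions that either blow up or have exponentially growing derivatives [10].
- There are singular SQG solutions of infinite energy [11].
- Blow-up occurs on the half-plane for modified equations whose velocity is *less* singular than that of SQG [12, 13].
- Córdoba, Domínguez, Lucas-Manchón and Martínez-Zoroa [14] proved blow-up *with a force* for modified equations whose velocity is *more* singular.

The paper [14] describes blow-up of classical SQG solutions in a local well-posedness regime as a major open problem, and explains why its mechanism does not reach SQG even with a force. See also [15].

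For $p>1/2$, define $X_p$ by the norm
$$\|f\|_{X_p}=\|m_p(D)f\|_{L^2},\qquad m_p(\xi)=(1+|\xi|^2)\log^p(e+|\xi|).$$
If $f\in X_p$, then $f$ and $u[f]$ are $C^1$ with bounded gradients. The usual energy method shows that (SQG) is locally well-posed in $X_p$; see Section 2.

**Theorem.** *For every $p>1/2$ there is a compactly supported $\theta_{\rm in}\in X_p$, smooth away from one point, whose unique solution $\theta\in C([0,1);X_p)$ of (SQG) satisfies*
$$\|\nabla\theta(t)\|_{L^\infty}\ge\frac{|\log(1-t)|}{1-t}\qquad\text{for all $t$ close to }1.$$
*Moreover, $\theta_{\rm in}$ is the limit in $X_p$ of $C_c^\infty$ data whose solutions $\theta^n$ are smooth on $[0,1]$ and satisfy $\|\nabla\theta^n(1)\|_{L^\infty}\to\infty$.*

To my knowledge this is the first finite-time singularity of a finite-energy classical SQG solution in a well-posedness class. There is no force and no boundary. By the symmetry $\theta\mapsto a\theta(z,at)$, arbitrarily small data in $X_p$ blow up. The theorem does not reach $H^s$ with $s>2$, $C^{1,\alpha}$ or $C^\infty$ data, and those cases remain open.

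### The mechanism

All solutions are odd in $y$. We call the invariant line $y=0$ the *wall*.

A blob with small gradient $G$, stretched along the wall by a factor $\Lambda$, becomes a filament with gradient $G\Lambda$. The filament itself produces almost no hyperbolic strain, which is the obstruction noted in [14]. But it is shear-unstable, and its unstable waves do produce strain.

These waves grow from tiny seeds. Superposing different wavelengths, we can make the strain at a wall particle approximate $\epsilon$ times any prescribed function of time. We then nest about $1/\epsilon$ blobs at widely separated scales. Their strains add, and they stretch all smaller blobs by a further large factor in half the previous time. This repeats indefinitely.

The number of blobs limits the regularity of the data, so $\epsilon$ must not be too small. We therefore tune the filament so that no wave grows appreciably faster, per unit wavenumber, than the waves we use.

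A cascade of filament instabilities was proposed as a route to SQG singularities on physical and numerical grounds; see [16, 17, 18]. Nesting separated layers follows [19, 20] and [1, 2]. High-order approximate solutions for unstable flows go back to Grenier [21], and their truncation at large order in a Gevrey class is used in [22, 6]. The time-dependent exponential Fourier weight is that of Duchon and Robert [23].

## 2. Preliminaries

Write $\{f,g\}=f_xg_y-f_yg_x=\nabla^\perp f\cdot\nabla g$ and $f=\int e^{iz\cdot\xi}\hat f\,d\xi$. Set
$$[f]_r=\int|\xi|^r|\hat f|\,d\xi,\qquad \|f\|_{\mathcal F^r}=[f]_0+[f]_r .$$
Then $[f]_r$ bounds the $r$-th derivatives of $f$ and $u[f]$. By Cauchy–Schwarz, $H^{r+2}\subset\mathcal F^r$, and $X_p\subset\mathcal F^1$ for $p>1/2$.

Let $m=m_p$ or $m=|\xi|^r$ with $r\ge1$. Treating $|\xi|\le|\xi'|/2$ and $|\xi|>|\xi'|/2$ separately gives
$$|m(\xi+\xi')-m(\xi')|\,|\xi'|\le C\big(|\xi|m(\xi')+m(\xi)|\xi'|\big).$$
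Young's inequality then bounds the commutator $[m(D),u\cdot\nabla]\theta$, so smooth solutions satisfy
$$\tfrac{d}{dt}\|m(D)\theta\|_{L^2}\le C[\theta]_1\|m(D)\theta\|_{L^2}.\tag{2.1}$$
Together with the $L^2$ estimate for differences, this gives local well-posedness in $X_p$ in the standard way. It also shows that a smooth solution continues as long as $\int[\theta]_1dt<\infty$.

Call a function *regular* if it is real, smooth, odd in $y$ and compactly supported in space. For regular $\theta$ the wall is invariant, and on it $\nabla u=\operatorname{diag}(\sigma,-\sigma)$. The *strain* of a wall trajectory is the value of $\sigma=\partial_xu_1$ along it.

**Lemma 1.** *Let $\mathcal M=(-a_1^2\partial_x^2-a_2^2\partial_y^2)^{-1/2}$, where $a_1,a_2$ are smooth positive functions on a compact time interval $I$. Put $\Omega=\max(1/a_1,1/a_2)$. Let $\bar v$ be regular, with*
$$\bar v_t+\{\mathcal M\bar v,\bar v\}=f,\qquad \|\bar v\|_{\mathcal F^5}\le A,\qquad A\ge1 .$$
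*Let $w_0$ be regular, and suppose that*
$$\mathcal E:=\Big(\|w_0\|_{H^4}+\int_I\|f\|_{H^4}\Big)\exp\Big(CA\int_I\Omega\Big)<1,$$
*where $C$ is an absolute constant. Then $v_t+\{\mathcal Mv,v\}=0$, with data $\bar v+w_0$ at either endpoint, has a regular solution on $I$, and $\|v-\bar v\|_{H^4}\le\mathcal E$.*

*Proof.* The symbol of $\nabla^\perp\mathcal M$ is bounded by $\Omega$. The difference $w=v-\bar v$ solves
$$w_t+\{\mathcal M(\bar v+w),w\}+\{\mathcal Mw,\bar v\}=-f.$$
The $H^4$ energy estimate gives
$$\big|\tfrac d{dt}\|w\|_{H^4}\big|\le C\Omega(A+\|w\|_{H^4})\|w\|_{H^4}+\|f\|_{H^4}.$$
Gronwall's inequality and continuation prove the claim. The equation preserves smoothness, oddness and compact support. ∎

## 3. An unstable filament

For $q\ge0$ let $K_q=(q^2-\partial_y^2)^{-1/2}$. On odd functions, identified with functions on $y>0$, its kernel is
$$\Gamma_q(y,y')=\frac1{2\pi}\int_0^\infty e^{-q^2\tau}\Big(e^{-(y-y')^2/4\tau}-e^{-(y+y')^2/4\tau}\Big)\frac{d\tau}\tau .$$
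As $q\downarrow0$,
$$0\le\Gamma_q\uparrow\Gamma_0=\frac1\pi\log\frac{y+y'}{|y-y'|},\qquad 0\le\partial_y\Gamma_q(0,y')\uparrow\frac2{\pi y'} .\tag{3.1}$$

Put $\varphi=(1+\sqrt5)/2$, $y_1=1$ and $y_2=\varphi^3=2+\sqrt5$. Then
$$y_2^2-y_1^2=4y_1y_2,\qquad \frac{y_2+y_1}{y_2-y_1}=\varphi.\tag{3.2}$$
For small $d>0$, let $\rho_1,\rho_2$ be probability densities supported within distance $d$ of $y_1,y_2$. Take them of Gevrey class 2, meaning that their $n$-th derivatives are bounded by $C^{n+1}n!^2$. Let $\Theta$ be the smooth odd function with
$$\Theta'=\frac{\pi}{\log\varphi}(\rho_1-\rho_2)\quad\text{on }y>0 .$$
It is supported in $\frac12<|y|<5$, and $\Theta(2)>3$. Its velocity is the shear $(V(y),0)$, where
$$V=-\partial_yK_0\Theta=\frac1\pi\int_0^\infty\log|y^2-y'^2|\,\Theta'(y')\,dy' .$$
Up to sign, $V$ is the Hilbert transform of $\Theta$, so it is also of Gevrey class 2.

Odd perturbations of the form $\Theta'\zeta$ are governed by the operator and wall functional
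$$B_q\zeta=V\zeta+K_q(\Theta'\zeta),\qquad \omega_q(\zeta)=\partial_yK_q(\Theta'\zeta)\big|_{y=0},$$
on $\mathcal H=L^2(\rho_1dy)\oplus L^2(\rho_2dy)$. By (3.1) they are bounded uniformly in $q$, and they converge in norm to $B_0$ and $\omega_0$ as $q\to0$. Let $\zeta_+\in\mathcal H$ be the pair of constants $(1,-i)$.

**Lemma 2.** *Let $0<\eta<1/10$. If $d$ is small enough, the following hold.*

(a) *For all $q\ge0$, $\ |\operatorname{Im}\langle B_q\zeta,\zeta\rangle|\le(1+\eta)\|\zeta\|^2$.*

(b) *$B_0$ has a simple isolated eigenvalue $c$ with $\operatorname{Im}c\ge1-\eta/2$. Its spectral projection $\Pi$ satisfies $\|e^{-isB_0}(1-\Pi)\|\le Ce^{s/4}$ for $s\ge0$.*

(c) *The eigenvector $\zeta_*=\Pi\zeta_+$ satisfies $\omega_0(\zeta_*)\ne0$.*

*Proof.* In block form,
$$B_q=\begin{pmatrix}D_{1,q}&-T_q\\T_q^*&D_{2,q}\end{pmatrix},$$
with self-adjoint diagonal blocks. The kernel of $T_q$ is $\pi\Gamma_q/\log\varphi$. By (3.1) and (3.2) it takes values in $[0,1+O(d)]$, and it equals $1+O(d)$ when $q=0$. Hence $\|T_q\|\le1+O(d)$, which proves (a).

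When the diagonal blocks at $q=0$ act on constants, the singular logarithms cancel:
$$\log\varphi\cdot D_{1,0}1=2\int\log(y+y')\rho_1\,dy'-\int\log|y^2-y'^2|\rho_2\,dy'=\log\frac{4y_1^2}{y_2^2-y_1^2}+O(d),$$
$$\log\varphi\cdot D_{2,0}1=\int\log|y^2-y'^2|\rho_1\,dy'-2\int\log(y+y')\rho_2\,dy'=\log\frac{y_2^2-y_1^2}{4y_2^2}+O(d).$$
By (3.2), both right sides equal $-3\log\varphi+O(d)$. Split $\mathcal H$ into pairs of constants and their orthogonal complement. Since the diagonal blocks are self-adjoint, we obtain, in operator norm,
$$B_0=B^\circ+O(d),\qquad B^\circ=\begin{pmatrix}-3&-1\\1&-3\end{pmatrix}\oplus B',$$
with $B'$ self-adjoint.

The operator $B^\circ$ is normal. Its resolvent is therefore bounded by the inverse distance to its spectrum, however large $B'$ is. It has the simple eigenvalue $-3+i$, with eigenvector $\zeta_+$, and the rest of its spectrum lies in the closed lower half-plane.

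By a Neumann series, $B_0$ has a simple eigenvalue $c=-3+i+O(d)$ with $\Pi\zeta_+=\zeta_++O(d)$, and the rest of its spectrum has imaginary part at most $O(d)$. Since $B_0$ is bounded, (b) follows. Finally,
$$\omega_0(\zeta_*)=\frac2{\log\varphi}\Big(\frac1{y_1}+\frac i{y_2}\Big)+O(d)\ne0 .\qquad∎$$

Fix $\eta$ and such a $d$. The filament will have a time-dependent aspect ratio $\kappa(s)$, smooth on $[-S,0]$, which satisfies
$$S\ge S_1,\qquad 0<\kappa\le q_0\ \text{ on }[-S,0],\qquad\kappa\le1/S_1\ \text{ on }[-S_1,0].\tag{H}$$
Increasing $S_1$ strengthens this hypothesis. The next lemma shows that growing waves can produce any strain history at the wall particle $x=V(0)s$.

**Lemma 3.** *There is $q_0\in(0,1)$, depending only on $\eta$ and $\Theta$, with the following property. Let $b\in C_c((-\infty,0))$ be real and let $\nu>0$. There are finitely many $k_l\in[1,2]$ and constants $C,S_1$ such that, under (H), the equations*
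$$Z_l'=-ik_lB_{k_l\kappa(s)}Z_l$$
*have solutions with $Z_l(-S)\in\mathbb C\zeta_+$ and $\|Z_l(s)\|\le Ce^{(1-\eta)k_ls}$, for which*
$$\Sigma(x,s)=\operatorname{Re}\sum_l(-ik_l)e^{ik_lx}\,\omega_{k_l\kappa(s)}(Z_l(s))$$
*satisfies $|\Sigma(V(0)s,s)-b(s)|\le\nu e^{s/2}$ on $[-S,0]$.*

*Proof.* Fix $k\in[1,2]$ and solve $\zeta'=-ikB_{k\kappa}\zeta$ with $\zeta(-S)=\zeta_+$. Write $\zeta=\alpha(\zeta_*+r)$, with $\alpha$ scalar and $\Pi r=0$. With $D(s)=\|B_{k\kappa(s)}-B_0\|$,
$$\alpha'/\alpha=-ikc+O\big(D(1+\|r\|)\big),\qquad r'=-ik(B_0-c)r+O\big(D(1+\|r\|)^2\big).$$
On $\ker\Pi$, the semigroup generated by $-ik(B_0-c)$ is $O(e^{-s/2})$. For small $q_0$, a continuity argument gives
$$\|r(s)\|\le Ce^{-(s+S)/2}+C\int_{-S}^se^{-(s-s')/2}D(s')\,ds',\qquad\operatorname{Re}\frac{\alpha'}\alpha\ge(1-\eta)k .$$
Thus $Y_k=\zeta/\alpha(0)$ satisfies $\|Y_k(s)\|\le Ce^{(1-\eta)ks}$. As $S_1\to\infty$, it converges to $e^{-ikcs}\zeta_*$ on bounded intervals, uniformly under (H). Since $(1-\eta)k>1/2$,
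$$\sup_{[-S,0]}e^{-s/2}\big|\omega_{k\kappa}(Y_k)-e^{-ikcs}\omega_0(\zeta_*)\big|\to0 .\tag{3.3}$$

Let $\mu=-i(c-V(0))$, so that $\operatorname{Re}\mu>1/2$. The functions $e^{(k\mu-1/2)s}$, $k\in[1,2]$, span a dense subspace of $C_0((-\infty,0])$. Indeed, if a finite measure annihilates them, its Laplace transform vanishes on a segment in the open right half-plane, so the measure is zero.

Choose a finite sum with $|b-\sum a_le^{k_l\mu s}|\le\frac\nu2e^{s/2}$, and set $Z_l=ia_lY_{k_l}/(k_l\omega_0(\zeta_*))$. For large $S_1$, (3.3) gives the conclusion. ∎

## 4. Nonlinear waves on a filament of finite length

We now solve
$$\vartheta_s+\{\mathcal K\vartheta,\vartheta\}=0,\qquad\mathcal K=(-\kappa(s)^2\partial_x^2-\partial_y^2)^{-1/2}.\tag{4.1}$$
Fix a Gevrey-2 cutoff $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put
$$\Phi(X,y)=\chi(X)\Theta(y),\qquad\vartheta_0(x,y)=\Phi(\delta x,y).$$

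**Proposition 4.** *There is an absolute constant $C_0$ with the following property. Given $b$ and $\nu$ as in Lemma 3, let $S_1$ be large enough. Assume (H), put $J=S/\min\kappa$, and suppose that*
$$0<\epsilon\le J^{-C_0}e^{-100\eta S},\qquad\epsilon^J\le\delta\le\epsilon^2.\tag{4.2}$$
*Then (4.1) has a regular solution on $[-S,0]$ with the following properties.*

(i) *$\vartheta(-S)$ is supported in $\operatorname{supp}\vartheta_0$, and $\|\vartheta(-S)-\vartheta_0\|_{W^{4,\infty}}\le e^{-S/2}$.*

(ii) *$\|\vartheta(s)-\vartheta_0\|_{\mathcal F^1}\le\epsilon^{4/5}$ for all $s$.*

(iii) *The wall trajectory with $x(0)=0$ stays in $|x|\le1/\delta$. Its strain $\varsigma=-\partial_x\partial_y\mathcal K\vartheta$ satisfies*
$$|\varsigma(s)-\epsilon b(s)|\le\nu\epsilon e^{s/2}+\epsilon^{3/2}.$$

*Proof.* Let $M=\lceil J^2\rceil$ and $R=M^2$. The letter $P$ denotes a quantity bounded by an absolute power of $J$. Constants $C$ may depend on $\eta,\Theta,b,\nu$, and we take $S_1$ so large that they are at most $J$.

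**Step 1: norms.** A *profile* is a smooth complex function $f(X,y)$ that is odd in $y$ and supported in $\operatorname{supp}\Phi$. For integers $r\le4M$ and smooth $f$ on $\mathbb R^2$, set
$$\|f\|_r=\sum_{|\alpha|\le r}\frac{\|\partial^\alpha f\|_{L^2}}{R^{|\alpha|}\alpha!}.$$
Leibniz' rule and Sobolev embedding give
$$\|\nabla f\|_r\le P\|f\|_{r+1},\qquad\|fg\|_r\le P\|f\|_{r+2}\|g\|_r.\tag{4.3}$$
Every derivative of a profile has zero mean in $y$ and is supported in $|y|\le5$. Taking a primitive in $y$, we get
$$\||D_y|^{-1}f\|_r\le C\|f\|_r\qquad\text{for profiles }f.\tag{4.4}$$
For $1\le|\alpha|\le4M$ we have $\alpha!\le(4M)^{|\alpha|-1}$. Hence each fixed Gevrey-2 function $g$ satisfies
$$\sum_{1\le|\alpha|\le4M}\frac{\|\partial^\alpha g\|_{L^\infty}}{R^{|\alpha|}\alpha!}\le\frac CR.\tag{4.5}$$
In particular, fixed Gevrey-2 profiles have $\|\cdot\|_r\le C$.

**Step 2: the linear flow.** For $k\in\mathbb R$, consider the equation for profiles
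$$f_s+\mathcal L_kf=0,\qquad\mathcal L_kf=ik\chi(X)(Vf+\Theta'K_qf),\qquad q=|k|\kappa(s).$$
We claim that, uniformly in $k$ and $r\le4M$,
$$\|f(s)\|_r\le Ce^{(1+2\eta)|k|(s-s')}\|f(s')\|_r\qquad(s\ge s').\tag{4.6}$$

First fix $X$ and write $f=f^0+\Theta'\zeta$, where $f^0=e^{-ik\chi V(s-s')}f(s')$ and
$$\zeta_s=-ik\chi(B_q\zeta+K_qf^0),\qquad\zeta(s')=0 .$$
By Lemma 2(a),
$$\tfrac d{ds}\|\zeta\|\le|k|\big((1+\eta)\|\zeta\|+C\|f(s')\|_{L^2_y}\big).$$
So the propagator has $L^2$ norm at most $Ce^{(1+\eta)|k|(s-s')}$.

Now apply $\partial^\alpha$. If $\alpha$ contains no $y$-derivative, $\partial^\alpha f$ solves the same equation with source
$$-ik\big([\partial^\alpha,\chi V]f+[\partial^\alpha,\chi\Theta']K_qf\big).$$
If $\alpha$ contains a $y$-derivative, move $ik\chi\Theta'\partial^\alpha K_qf$ to the source as well. The remaining evolution is then unitary, and $\|\partial^\alpha K_qf\|_{L^2}\le\|\partial^{\alpha-(0,1)}f\|_{L^2}$.

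By (4.4) and (4.5), the $L^2$ norms of all these sources, summed with weights $1/(R^{|\alpha|}\alpha!)$, total at most $C|k|\|f\|_r/R$. Duhamel's formula and Gronwall's inequality give (4.6), since $C/R\le\eta$.

**Step 3: the expansion.** Consider finite sums
$$w=\sum_ke^{ikx}w_k(\delta x,y,s)$$
whose coefficients are profiles with $w_{-k}=\overline{w_k}$. On the coefficient $w_k$, the derivative $\partial_x$ acts as $ik+\delta\partial_X$, and $\mathcal K$ acts with symbol
$$\big(\kappa^2(k+\delta\xi_1)^2+\xi_2^2\big)^{-1/2}\le|\xi_2|^{-1}.$$
We measure the list of coefficients by
$$\mathcal N_r(w)=\sum_k\ \sup_{-S\le s\le0}e^{(1+2\eta)|k||s|}\|w_k(s)\|_r .$$
The weight is submultiplicative in $k$.

For $\vartheta=\vartheta_0+w$, equation (4.1) reads
$$w_s+\mathcal Lw=F_0+F_1w+F_2(w,w),$$
where $(\mathcal Lw)_k=\mathcal L_kw_k$ and
$$F_0=-\{\mathcal K\vartheta_0,\vartheta_0\},\quad F_1w=\mathcal Lw-\{\mathcal K\vartheta_0,w\}-\{\mathcal Kw,\vartheta_0\},\quad F_2(w,w')=-\{\mathcal Kw,w'\}.$$
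The coefficients of these three terms are again profiles. If $w,w'$ have frequencies $|k|\le2M$, and $r\le4M-3$, then
$$\mathcal N_r(F_0)\le P\delta,\quad\mathcal N_r(F_1w)\le P\delta\,\mathcal N_{r+3}(w),\quad\mathcal N_r(F_2(w,w'))\le P\,\mathcal N_{r+3}(w)\,\mathcal N_{r+3}(w').\tag{4.7}$$
These bounds follow from (4.3) and (4.4) once the factors $\delta$ are accounted for. Each term of $F_0$ and $F_1$ contains $\delta\partial_X$ or one of two differences of multipliers:
$$\left|\frac{k+\delta\xi_1}{\sqrt{\kappa^2(k+\delta\xi_1)^2+\xi_2^2}}-\frac k{\sqrt{\kappa^2k^2+\xi_2^2}}\right|\le\frac{\delta|\xi_1|}{|\xi_2|},\qquad\left|1-\frac{|\xi_2|}{\sqrt{\kappa^2\delta^2\xi_1^2+\xi_2^2}}\right|\le\frac{\delta|\xi_1|}{|\xi_2|}.\tag{4.8}$$
The first compares $\partial_x\mathcal K$ with $ikK_{|k|\kappa}$, and follows by differentiating in $k$. The second compares $-\partial_y\mathcal K\vartheta_0$ with $\chi V$.

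Let $\mathcal Df$ denote the solution of $w_s+\mathcal Lw=f$ with $w(-S)=0$. By (4.6), $\mathcal N_r(\mathcal Df)\le CS\,\mathcal N_r(f)$.

Let $w^1$ solve $w_s+\mathcal Lw=0$ with the odd data
$$w^1(-S)=\epsilon\,\chi(\delta x)\,\Theta'(y)\operatorname{Re}\sum_le^{ik_lx}Z_l(-S)\qquad(y>0).$$
Each $Z_l(-S)$ is a pair of constants of size at most $Ce^{-(1-\eta)k_lS}$. Since $k_l\le2$, (4.6) gives
$$\mathcal N_{4M}(w^1)\le C\epsilon_1,\qquad\epsilon_1:=\epsilon e^{6\eta S}.$$
For $2\le m\le M$ define
$$w^m=\mathcal D\Big(\mathbf 1_{m=2}F_0+F_1w^{m-1}+\sum_{n+n'=m}F_2(w^n,w^{n'})\Big).$$
The frequencies of $w^m$ satisfy $|k|\le2m$. We claim that, for some $Q$ bounded by an absolute power of $J$,
$$\mathcal N_{4M-3m}(w^m)\le Q^{2m-1}\epsilon_1^m\le\epsilon^{9m/10}.\tag{4.9}$$
Indeed, (4.7), the inequality $\delta\le\epsilon_1^2$ and the induction hypothesis bound the left side by $3MP\,Q^{2m-2}\epsilon_1^m$, with $P$ independent of $m$ and $Q$. So $Q=3MP$ works. The second inequality follows from (4.2) when $C_0$ is large. We also take $C_0$ so large that each of the finitely many factors $P$ below is at most $\epsilon^{-1/100}$.

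**Step 4: the exact solution.** For sums with frequencies $|k|\le4M$,
$$\|w\|_{\mathcal F^5}\le P\,\mathcal N_7(w),\qquad\|w\|_{H^4}\le P\delta^{-1/2}\mathcal N_4(w).$$
Hence $\bar\vartheta=\vartheta_0+\sum_{m\le M}w^m$ has $\|\bar\vartheta\|_{\mathcal F^5}\le C$. Its residual in (4.1) is
$$-F_1w^M-\sum_{n,n'\le M<n+n'}F_2(w^n,w^{n'}).$$
The $H^4$ norm of this residual is at most $P\epsilon^{-J/2}\epsilon^{9M/10}\le\epsilon^{M/2}$.

Apply Lemma 1 with $\Omega=1/\kappa$, so that $\int\Omega\le J$. It gives a regular solution with $\vartheta(-S)=\vartheta_0+w^1(-S)$ and
$$\|\vartheta-\bar\vartheta\|_{H^4}\le S\epsilon^{M/2}e^{CJ}\le\epsilon^2 .$$
The formula for $w^1(-S)$ gives (i). Estimate (4.9) gives (ii), and also
$$\|\vartheta-\vartheta_0-w^1\|_{\mathcal F^1}\le\epsilon^{7/4}.$$

The symbols of $\partial_y\mathcal K$ and $\partial_x\partial_y\mathcal K$ are bounded by $1$ and $|\xi_1|$. The linear flow does not couple different values of $X$, so for $|\delta x|\le1$ we have
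$$w^1=\epsilon\,\Theta'\operatorname{Re}\sum_l e^{ik_lx}Z_l(s).$$
By (4.8), on this part of the wall the velocity is $V(0)+O(\epsilon^{4/5})$ and the strain is $\epsilon\Sigma(x,s)+O(\epsilon^{7/4})$. Therefore $x(s)=V(0)s+O(S\epsilon^{4/5})$, which stays in $|x|\le1/\delta$. Since $|\partial_x\Sigma|\le C$, Lemma 3 gives (iii). ∎

## 5. One layer in a given strain

Given a smooth function $\sigma$ on $[0,1]$, consider
$$g_t+\big(\sigma(t)(x,-y)+u[g]\big)\cdot\nabla g=0.\tag{5.1}$$
Put
$$\Lambda(t)=\exp\int_0^t\sigma,\qquad\tau(t)=\int_t^1\frac{dt'}{\Lambda(t')}.$$
For constants $G,h>0$, the substitution
$$g(x,y,t)=G\,\vartheta\Big(\frac{hx}\Lambda,\Lambda y,s\Big),\qquad s=-Gh\,\tau(t),\qquad\kappa=\frac h{\Lambda^2}\tag{5.2}$$
turns (5.1) into (4.1), because $(-\Delta)^{-1/2}g$ becomes $G\Lambda^{-1}\mathcal K\vartheta$. Wall trajectories correspond under this substitution. Along them, $\sigma_g:=\partial_xu_1[g]$ equals $\dot s\,\varsigma(s)$, where $\dot s=Gh/\Lambda$.

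### Parameters

Fix $p>1/2$ and make the following choices in order.

1. Set $\gamma=1/(10(p+1))$ and $\eta=10^{-4}\gamma$. This fixes $\Theta$, $\Phi$ and $q_0$.
2. Take an integer $\lambda$ with $\lambda^\gamma>16$ and $\lambda\ge4C_*$. Here $C_*$ is the constant in (5.11), which depends only on $\Phi$ and $q_0$.
3. For $a=1,\dots,2^{8\lambda}$, take a continuous $b_a\ge0$ with integral $1$, supported in $[-a\sqrt{1+1/\lambda},-a]$.
4. Set $\nu=1/(16C_\lambda\log\lambda)$, with $C_\lambda$ from (5.6). Take $S_1$ so that Proposition 4 applies to every $b_a$.
5. Take $j_1$ with $2^{j_1}\ge\max(S_1^2,16\log\lambda)$.

Put $t_j=1-2^{-j}$ and $I_j=[t_j-2^{-j}/\lambda,\,t_j]$.

**Definition.** For $j\ge j_1$, a smooth $\sigma$ is *$j$-admissible* if $\sigma=\sigma^++\sigma^\flat$, where:

- $\sigma^+\ge0$ is supported in $I_{j_1}\cup\dots\cup I_j$;
- $\int_{I_i}\sigma^+=\log\lambda$ for $j_1\le i<j$, and $\int_{I_j}\sigma^+\le\log\lambda$;
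- $|\sigma^\flat(t)|\le\frac12\min\big(2^j,(1-t)^{-1}\big)$.

So $\Lambda$ is roughly a staircase, rising by a factor $\lambda$ on each short interval $I_i$.

**Proposition 5.** *There are $j_0>j_1$, a constant $C$, and positive integers $N_j$, with $N_j=\lceil\lambda^{\gamma j}\rceil$ for $j\ge j_0$, such that the following holds. Put $\epsilon_j=(\log\lambda)/N_j$. For every $j\ge j_1$ and every $j$-admissible $\sigma$, equation (5.1) has a regular solution $g$ on $[0,1]$ and a wall trajectory $z_g$ with these properties.*

(a) *Along $z_g$ we have $\sigma_g=\epsilon_j(\beta+\beta^\flat)$. Here $\beta\ge0$ is supported in $I_j$, $\int\beta=1$, and*
$$|\beta^\flat(t)|\le\frac{2^j\min(1,\varrho^{-2})}{16\log\lambda}+2^{-j},\qquad\varrho=2^j(1-t).$$

(b) *$g(0)$ is supported in $\{|z|\le C,\ |y|\ge1/4\}$, $\ |z_g(0)|\le C$, and $\|g(0)\|_{H^4}\le C\lambda^{-j/2}$.*

(c) *$[g(t)]_1\le C\lambda^{-j/2}\max(\Lambda(t),1/\Lambda(t))$, and $\int_0^1[g]_1dt\le j^C$.*

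(d) *If $j\ge j_0$ and $t\ge t_j$, then $\Lambda(t)\ge1$, and $g(0,y,t)\ge8j2^jy$ at $y=2/\Lambda(t)$.*

*Proof.* **Step 1: consequences of admissibility.** For $t\le t'<1$,
$$\Big|\log\frac{\Lambda(t')}{\Lambda(t)}-\int_t^{t'}\sigma^+\Big|\le\frac12\log\frac{1-t}{1-t'}.\tag{5.3}$$
On $[t_j,1]$, $\Lambda$ varies by at most a factor $e^{1/2}$.

The interval $(t,t+(1-t)/4)$ meets at most one of the intervals $I_m$, and none if $t=t_i$. Integrating the bounds (5.3) therefore gives
$$\frac{1-t}{8\lambda}\le\Lambda(t)\tau(t)\le2(1-t),\qquad\Lambda(t_i)\tau(t_i)\ge\frac{2^{-i}}8.\tag{5.4}$$
Since $-\dot\tau/\tau=1/(\Lambda\tau)$, it follows that
$$\Big(\frac{1-t}{1-t'}\Big)^{1/2}\le\frac{\tau(t)}{\tau(t')}\le\Big(\frac{1-t}{1-t'}\Big)^{8\lambda}.\tag{5.5}$$

We will choose an index $i<j$, an integer $1\le a\le2^{8\lambda}$, and numbers $h,\delta$. Define $G$ by $Gh=a/\tau(t_j)$, so that
$$s=-a\,\tau(t)/\tau(t_j),\qquad S:=|s(t_i)| .$$
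On $[t_i,1]$ we define $g$ and $z_g$ by (5.2) and Proposition 4, with $b=b_a$ and $\epsilon=\epsilon_j$.

Put $\beta=\dot s\,b_a(s)$. For $\varrho\ge1$, (5.5) gives $|s|\ge a\varrho^{1/2}$. Hence $\beta$ is supported in $I_j$, and it has integral $1$.

By (5.4), $\dot s\le8\lambda|s|/(1-t)$. On $[t_j,1]$ we also have $\dot s\le2a2^j$. Using $|s|e^{-|s|/2}\le C|s|^{-2}$, we get
$$\dot s\,e^{s/2}\le C_\lambda2^j\min(1,\varrho^{-2}),\tag{5.6}$$
where $C_\lambda$ depends only on $\lambda$. By Proposition 4(iii) and the choice of $\nu$, (a) holds on $[t_i,1]$ provided that
$$\dot s\,\epsilon_j^{1/2}\le2^{-j}\quad\text{on }[t_i,1].\tag{5.7}$$

**Step 2: large $j$, times $t\ge t_i$.** In Steps 2 and 3, $j\ge j_0$, where $j_0$ is large and independent of $\sigma$.

Let $S^*=30j\log\lambda$, and let $i$ be the least index with $\tau(t_i)/\tau(t_j)\le S^*$. By (5.5),
$$\frac{\log_2S^*}{8\lambda}-1\le j-i\le2\log_2S^*,\qquad\frac{\tau(t_i)}{\tau(t_j)}>2^{-8\lambda}S^*.$$
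We can therefore choose $a\le2^{8\lambda}$ with $S^*\le S\le2S^*$.

Put $W=\Lambda(t_i)$. By (5.3), $\lambda^{0.9j}\le W\le\lambda^{1.1j}$, and
$$\tfrac13(\lambda/2)^{m-i}W\le\Lambda(t)\le2(2\lambda)^{j-i}W\qquad(t\ge t_m,\ i\le m<j).\tag{5.8}$$
Choose $h=q_0W^2/9$ and $\delta=1/h$. Since $G=S/(h\tau(t_i))$, (5.4) gives
$$4S2^i\le GW\le72S2^i/q_0,\qquad\text{and hence}\qquad G\le\lambda^{-3j/4}.\tag{5.9}$$

We check the three required conditions.

- *Condition (H).* By (5.8), $\kappa\le q_0$. If $|s|\le S_1$, then $\varrho\le S_1^2$, so $t\ge t_m$ with $m=j-\lceil2\log_2S_1\rceil$. Since $j-i\to\infty$, (5.8) gives $\kappa\le1/S_1$ there.
- *Condition (4.2).* By (5.8) and $j-i=O(\log j)$, we have $J\le j^C$. Also $e^{100\eta S}\le\lambda^{0.6\gamma j}$, while $\epsilon_j$ is comparable to $\lambda^{-\gamma j}$. Finally, $\lambda^{-2.2j}\le\delta\le\lambda^{-j}$ and $J\ge S\to\infty$.
- *Condition (5.7).* We have $\dot s\le3Gh/W\le24S2^j$ and $\lambda^{\gamma/2}>4$.

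So $g$ is defined on $[t_i,1]$ and satisfies (a) there. Since $\kappa\le1$, Proposition 4(ii) gives
$$[g]_1\le CG\Lambda=C\dot s/\kappa,\qquad\int_{t_i}^1[g]_1dt\le CJ .$$
This proves (c) on $[t_i,1]$.

For $t\ge t_j$, (5.8) and (5.9) give $\Lambda\ge1$ and $G\Lambda\ge S2^{j-1}\ge8j2^j$. Moreover, $g(0,2/\Lambda,t)=G\vartheta(0,2,s)\ge2G$. This proves (d).

**Step 3: large $j$, times $t\le t_i$.** We solve backward from $t_i$. Write $g=G\,v(x/\Lambda,\Lambda y,t)$. Then $v_t+\{\mathcal Mv,v\}=0$, where $\mathcal M$ has symbol
$$G(\Lambda^{-2}\xi_1^2+\Lambda^2\xi_2^2)^{-1/2}\le\frac G{\Lambda|\xi_2|}.\tag{5.10}$$

Apply Lemma 1 with $\bar v=\Phi$ and $\Omega=G\max(\Lambda,1/\Lambda)$. Since $\Phi$ is odd, (5.10) bounds the residual in $H^4$ by $CG/\Lambda$. Its time integral is at most $CG$, because $\tau(0)\le2$. By Proposition 4(i) and $\delta h=1$,
$$\|v(t_i)-\Phi\|_{H^4}\le Ch^4e^{-S/2}\le C\lambda^{-6j}.$$

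The staircase shape makes $\int\Omega$ small. By (5.3):

- on $I_i$, which has length $2^{-i}/\lambda$, we have $\Lambda\le2W$;
- on $[t_{m-1},t_m]\setminus I_i$, for $j_1\le m\le i$, we have $\Lambda\le2^{(i-m+1)/2}\lambda^{-\max(1,i-m)}W$;
- on $[0,t_{j_1-1}]$, we have $\Lambda\le(1-t)^{-1/2}$.

Summing, and using (5.9),
$$\int_0^{t_i}\Omega\,dt\le\frac{CGW2^{-i}}\lambda\le\frac{C'S}{q_0\lambda},$$
with absolute constants $C,C'$. Since $S\le60j\log\lambda$, the quantity $\mathcal E$ of Lemma 1 satisfies
$$\mathcal E\le C\lambda^{-3j/4}\,\lambda^{C_*j/\lambda}\le C\lambda^{-j/2}<1,\tag{5.11}$$
where $C_*$ depends only on $\Phi$ and $q_0$.

Thus $v$ exists on $[0,t_i]$, with $\|v\|_{H^4}\le C$. This gives (c) on that interval and the norm bound in (b).

By (5.10), the velocity $U=\nabla^\perp\mathcal Mv$ satisfies
$$|U_1|+|\partial_1U_1|\le CG/\Lambda,\qquad|U_2|\le CG|y|/\Lambda .$$
So points of the support and the marked wall particle move by $O(G)$ in these coordinates. This proves the rest of (b). Finally, $\Lambda\ge2^{-j/2}$ on $[0,t_i]$, so
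$$|\sigma_g|\le CG/\Lambda\le\epsilon_j2^{-j}.$$
This completes (a).

**Step 4: $j_1\le j<j_0$.** For these finitely many $j$, $\Lambda$ is bounded above and below independently of $\sigma$. Take $i=0$ and $a=1$. By (5.5), $S_1\le S\le2^{8\lambda j_0}$.

Fix $h$ so small that $\kappa\le\min(q_0,1/S_1)$. Then $G$, $J$ and $\dot s$ are bounded independently of $\sigma$. Take $N_j$ so large that (4.2) and (5.7) hold with $\delta=\epsilon_j^2$. Step 1 gives (a) on $[0,1]$. Proposition 4 gives (b) and (c) after enlarging $C$. ∎

## 6. Inserting a layer into an exact solution

**Lemma 6.** *There is an absolute constant $C_1\ge4$ with the following property. Let $\theta$ be a regular solution of (SQG) on $[0,1]$, with a wall trajectory $z_\theta$ of strain $\sigma$. Let $g$ be a regular solution of (5.1) for this $\sigma$, with a wall trajectory $z_g$. Suppose that, for some $L\ge1$:*

- *$\theta(0)=0$ for $|y|\le1/4$;*
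- *$\int_0^1([\theta]_1+[g]_1)\,dt\le L$;*
- *$\|\theta(0)\|_{\dot H^2}$, $\|\theta(0)\|_{\dot H^4}$, $\|g(0)\|_{H^4}$ and $|z_g(0)|$ are at most $e^L$, and $g(0)$ is supported in $|z|\le e^L$.*

*For $0<\ell\le e^{-C_1L}$, put $g^\ell(z,t)=\ell\,g((z-z_\theta(t))/\ell,t)$. Then the solution $\tilde\theta$ of (SQG) with data $\theta(0)+g^\ell(0)$ is regular on $[0,1]$, and $w=\tilde\theta-\theta-g^\ell$ satisfies*
$$\|w\|_{L^2}+[w]_0\le\ell^{3/2},\qquad[w]_1\le\ell^{1/3}.$$
*The strain $\tilde\sigma$ of its wall trajectory starting at $z_\theta(0)+\ell z_g(0)$ satisfies $|\tilde\sigma-\sigma-\sigma_g|\le\ell^{1/3}$.*

*Proof.* Let $E$ denote any quantity bounded by $e^{CL}$, with $C$ absolute. Estimate (2.1) also holds for $g$, with $[g]_1+|\sigma|$ in place of $[\theta]_1$, and $\int|\sigma|\le L$. So for all $t$,
$$\|\theta\|_{\dot H^2}+\|\theta\|_{\dot H^4}+[\theta]_2+\|g\|_{H^4}\le E .$$
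It follows that $z_g$ and the support of $g$ stay in $|z|\le E$. Since $|u_2[\theta]|\le[\theta]_1|y|$,
$$\theta(t)=0\quad\text{for }|y|\le e^{-L}/4.\tag{6.1}$$

The function $\bar\theta=\theta+g^\ell$ solves (SQG) with residual
$$f=\big(u[\theta](z)-u[\theta](z_\theta)-\nabla u[\theta](z_\theta)(z-z_\theta)\big)\cdot\nabla g^\ell+u[g^\ell]\cdot\nabla\theta .$$
The Taylor remainder is at most $E\ell^2$ on $\operatorname{supp}g^\ell$, and $\|\nabla g^\ell\|_{L^2}\le E\ell$. For the last term, $\|g^\ell\|_{L^1}\le E\ell^3$ and the velocity kernel is $O(|z|^{-2})$. By (6.1), the norm of $u[g^\ell]$ in $L^2(\operatorname{supp}\theta)$ is then at most $E\ell^3$. Therefore $\int_0^1\|f\|_{L^2}dt\le E\ell^3$.

The difference solves
$$w_t+u[\tilde\theta]\cdot\nabla w+u[w]\cdot\nabla\bar\theta=-f.$$
Since $[g^\ell]_1=[g]_1$, Gronwall's inequality gives $\|w\|_{L^2}\le E\ell^3$.

As long as $[w]_1\le1$, (2.1) gives $\|\tilde\theta\|_{\dot H^4}\le E\ell^{-2}$, and hence $\|w\|_{\dot H^4}\le E\ell^{-2}$. The interpolation inequality
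$$[w]_r\le C\|w\|_{L^2}^{(3-r)/4}\|w\|_{\dot H^4}^{(1+r)/4}\qquad(r=0,1)$$
gives $[w]_0\le E\ell^{7/4}$ and $[w]_1\le E\ell^{1/2}$. For large $C_1$ this closes the bootstrap on $[0,1]$ and proves the bounds on $w$.

The curve $\bar z=z_\theta+\ell z_g$ satisfies $\dot{\bar z}=u[\bar\theta](\bar z)+O(E\ell^2)$. The true trajectory therefore stays within $E\ell^{7/4}$ of it. Since $[\bar\theta]_2\le E/\ell$,
$$\tilde\sigma=\partial_xu_1[\bar\theta](\bar z)+O(E\ell^{1/2})=\sigma+\sigma_g+O(E\ell^{1/2}).\qquad∎$$

## 7. Proof of the Theorem

The scaling $\theta\mapsto\ell^{-1}\theta(\ell z,t)$ preserves (SQG), strains, $[\,\cdot\,]_1$ and the $\dot H^2$ norm. For a large constant $A$, put
$$L_j=A\lambda^{2\gamma j},\qquad r_j=e^{-C_1L_j}.$$
We take $A$ so large that $r_j^{1/3}\le\epsilon_j2^{-j}$ for all $j\ge j_1$.

### The induction

Group the steps $n=1,2,\dots$ into consecutive stages $j=j_1,j_1+1,\dots$, with $N_j$ steps in stage $j$. We construct regular solutions $\theta^n$ on $[0,1]$, wall trajectories $z^n$ with strains $\sigma^n$, and scales $\ell_n$. Start with $\theta^0=0$, $z^0=0$ and $\ell_0=1$.

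At a step $n$ in stage $j$, suppose that $\sigma^{n-1}$ is $j$-admissible. Let $g_n$ be the layer given by Proposition 5. Apply Lemma 6 to $\ell_{n-1}^{-1}\theta^{n-1}(\ell_{n-1}\,\cdot)$ and $g_n$, with $L=L_j$ and $\ell=r_j$, and then scale back. With $\ell_n=r_j\ell_{n-1}$, this gives
$$\theta^n=\theta^{n-1}+\tilde g_n+w_n,\qquad\tilde g_n=\ell_n\,g_n\Big(\frac{z-z^{n-1}(t)}{\ell_n},t\Big),\qquad w_n(0)=0,$$
where
$$\|w_n\|_{L^2}+[w_n]_0\le\ell_nr_j^{1/2},\qquad[w_n]_1\le\epsilon_j2^{-j},\qquad|\sigma^n-\sigma^{n-1}-\sigma_{g_n}|\le\epsilon_j2^{-j}.\tag{7.1}$$

We check the hypotheses of Lemma 6. The rescaled datum is a sum of horizontal translates of the $g_m(0)$, $m<n$, at scales $\ell_m/\ell_{n-1}\ge1$. So it vanishes for $|y|\le1/4$, and its $\dot H^2$ and $\dot H^4$ norms are at most $C\sum_iN_i\lambda^{-i/2}\le C$. The required time integral is at most
$$\sum_{i\le j}N_i(i^C+1)\le L_j$$
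when $A$ is large. The remaining hypotheses follow from Proposition 5(b).

We next check that admissibility persists. The main terms $\epsilon_j\beta$ add to $\sigma^+$. By the end of stage $j$ they contribute exactly $N_j\epsilon_j=\log\lambda$ on $I_j$. By Proposition 5(a) and (7.1), all errors through stage $j$ total at most
$$\sum_{i=j_1}^j\Big(\frac1{16}\min\Big(2^i,\frac{2^{-i}}{(1-t)^2}\Big)+2^{1-i}\log\lambda\Big)\le\frac14\min\Big(2^j,\frac1{1-t}\Big)+\frac14 .$$
This is within the allowed bound on $\sigma^\flat$. So the strain is $j$-admissible throughout stage $j$ and $(j+1)$-admissible at its end. The induction continues indefinitely.

### The initial datum

For $n$ in stage $j$,
$$\log(1/\ell_n)\le C_1\sum_{i\le j}N_iL_i\le C\lambda^{3\gamma j}.$$
A change of variables in Fourier space gives, for $\ell\le1$,
$$\|\ell f(\cdot/\ell)\|_{X_{p+1}}\le C\log^{p+1}(e/\ell)\,\|f\|_{H^4}.$$
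Since $\gamma+3\gamma(p+1)\le2/5$,
$$\sum_n\|\tilde g_n(0)\|_{X_{p+1}}\le C\sum_j\lambda^{\gamma j}\lambda^{3\gamma(p+1)j}\lambda^{-j/2}<\infty .$$
Define $\theta_{\rm in}=\sum_n\tilde g_n(0)=\lim\theta^n(0)\in X_{p+1}$.

We have $|z^n(0)-z^{n-1}(0)|\le C\ell_n$, and $\ell_n$ decreases at least geometrically. So the supports of the $\tilde g_n(0)$ shrink to one point. Hence $\theta_{\rm in}$ is compactly supported and smooth away from that point.

### The solution before time 1

Fix $T<1$. By (5.3), $\Lambda$ and $1/\Lambda$ are bounded on $[0,T]$, uniformly over all admissible strains. Proposition 5(c) and (7.1) give
$$\sum_n\sup_{t\le T}[\theta^n-\theta^{n-1}]_1\le\sum_jN_j\big(C_T\lambda^{-j/2}+\epsilon_j2^{-j}\big)<\infty .$$
By (2.1), the $\theta^n$ are bounded in $C([0,T];X_{p+1})$.

The $L^2$ and $L^\infty$ norms of each $g_n$ are conserved. With (7.1), this shows that $\theta^n$ is Cauchy in $C([0,1];L^2\cap L^\infty)$. Since $m_p/m_{p+1}\to0$ at infinity, $\theta^n$ converges in $C([0,T];X_p)$.

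The limit $\theta\in C([0,1);X_p)$ is a classical solution with datum $\theta_{\rm in}$. It is unique by the $L^2$ estimate for differences.

### Blow-up

Let $j\ge j_0$, let $n$ be a step in stage $j$, and let $t\in[t_j,1]$. Let $\Lambda$ be associated with $\sigma^{n-1}$, so that $1\le\Lambda(t)\le e^{L_j}$. Consider the point
$$z=z^{n-1}(t)+(0,y),\qquad y=2\ell_n/\Lambda(t).$$
By (6.1), $\theta^{n-1}(z,t)=0$. By Proposition 5(d), $\tilde g_n(z,t)\ge8j2^jy$. For large $j$, all remaining terms contribute at most
$$\sum_{m\ge n}[w_m]_0+\sum_{m>n}\|\tilde g_m\|_{L^\infty}\le C\ell_nr_j^{1/2}\le C\ell_ne^{-2L_j}\le y .$$
Hence $\theta^{n'}(z,t)\ge4j2^jy$ for every $n'\ge n$, and the same holds for $\theta$ when $t<1$.

All these functions vanish on the wall. For $t\in[t_j,t_{j+1}]$, the mean value theorem gives
$$\|\nabla\theta(t)\|_{L^\infty}\ge4j2^j\ge\frac{|\log(1-t)|}{1-t}.$$
Taking $t=1$ in the bound for $\theta^{n'}$ gives $\|\nabla\theta^{n'}(1)\|_{L^\infty}\to\infty$. This proves the Theorem. ∎
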